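\documentclass[aps,prb,preprint]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\Op}{\mathrm{Op}}
\begin{document}
\title{Pair description of a deformed quantum Hall droplet with application to nonlinear edge waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A droplet of $n$ electrons at $\nu=1$ with a short range pair interaction is studied for deformations as large as the droplet itself. Starting from the many body Schr\"odinger equation in the lowest Landau level, it is proved that for times of order $n^{3/2}$ the boundary moves with a normal velocity proportional to the tangential derivative of its curvature. The curvature therefore obeys the modified Korteweg--de Vries equation, with a coefficient given explicitly by the pseudopotentials. In the frame which follows the boundary the edge excitations are free bosons. This description reproduces the $n$ electron wave function with an error $O(1/n)$ in norm. The free boson spectrum of the circular droplet is the static special case.
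\end{abstract}
\maketitle

\section{Introduction}

While the bulk of a quantum Hall droplet is rigid, its boundary can be deformed at very little cost, so that the low energy dynamics of the droplet is that of its shape~\cite{wen}. Most microscopic work on this dynamics concerns small ripples on a disk. For $n$ electrons at $\nu=1$, Stone, Wyld and Schult~\cite{sws} found numerically that the interaction spectrum is that of free bosons. Marsili~\cite{marsili} wrote the interaction in terms of pairs of definite total angular momentum (TAM) and relative angular momentum (RAM). He argued that the power sums $S_k^+$ create these bosons as $n\to\infty$, and that a short range interaction gives them no velocity. His analysis refers to states whose angular momentum exceeds that of the disk by at most about $\sqrt n$. A deformation comparable with the size of the droplet carries instead an excess of order $n^2$. To our knowledge its motion under a short range interaction has been treated only within classical or effective models.

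The first part of this work extends the pair description to a droplet of arbitrary smooth shape. The interaction is written as an operator on the relative motion of a pair, which varies slowly with the position of the pair. This form is stable under quantized area preserving maps, and it gives the matrix elements near the boundary in terms of the geometry of the boundary.

The second part applies these formulas to the time evolution. The main result is that the boundary of the interacting droplet follows the nonlinear law
\[
v_\perp=\frac{\mu}{2}\,\frac{\partial\kappa}{\partial s},\qquad
\mu=\frac{2}{\sqrt\pi}\sum_{q\ \rm odd}\frac{q!!}{(q-1)!!}\,\epsilon_q .
\]
Here $v_\perp$ is the normal velocity, $\kappa$ the curvature, $s$ the arclength and $\epsilon_q$ the energy of a pair of RAM $q$. Lengths are in units of the radius $\sqrt{2n}$ and times in units of $n^{3/2}$. The excitations on top of the moving boundary are free bosons, and the resulting wave function differs from the exact one by $O(1/n)$. The strength and the range of the interaction are kept fixed as $n\to\infty$, and no Hartree approximation is made.

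\section{Pair description of a deformed droplet}

We work in the lowest Landau level (LLL), in the symmetric gauge and with unit magnetic length. The orbital $|l\rangle\propto z^le^{-|z|^2/4}$ is created by $c_l^+$, and $b^+|l\rangle=\sqrt{l+1}\,|l+1\rangle$. In the filled disk $|0\rangle$ the orbitals $l=0,\dots,n-1$ are occupied. Its radius is $R=\sqrt{2n}$, and we set
\[
h=1/n,\qquad \eta=n^{-1/2},\qquad \zeta=z/R=\sqrt I\,e^{i\theta},\qquad x=(\theta,I).
\]
The pair interaction is specified by its real pseudopotentials~\cite{haldane},
\begin{equation}
V=\sum_{q\ \rm odd}\epsilon_q\Pi_q,\qquad \sum_q|\epsilon_q|\,q^N<\infty\quad\hbox{for every }N,
\label{V}
\end{equation}
where $\Pi_q$ projects a pair on RAM $q$. This class contains the hard core, Gaussian and Yukawa potentials and all bounded central potentials of finite range. No condition of sign or monotonicity is imposed.

Let $\phi_q$ be the orthonormal Hermite functions. Their differential equation gives $[\phi_q'^2+(2q+1-\xi^2)\phi_q^2]'=-2\xi\phi_q^2$. Since $\phi_q(0)=0$ for odd $q$, the constant of the Introduction has the two expressions
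\begin{equation}
\mu=\sum_q\epsilon_q\,\phi_q'(0)^2=2\sum_q\epsilon_q\int_0^\infty \xi\,\phi_q(\xi)^2d\xi .
\label{mu}
\end{equation}

A {\em symbol} is a smooth function $a(x)=\sum_ja_j(I)e^{ij\theta}$ which vanishes for $I$ outside a compact subset of $(0,\infty)$. It defines the one body operator
\begin{equation}
\Op(a)_{ll'}=a_{l-l'}\big(h(l+l'+1)/2\big).
\label{op1}
\end{equation}
A {\em pair symbol} $w(x;u,u')$ has the same properties in $x$. In addition it is odd in $u$, odd in $u'$, and rapidly decreasing in $(u,u')$ together with all its derivatives. It defines the two body operator
\begin{gather}
\Op_2(w)_{l_1l_2;l_3l_4}=\eta\,w_j(I;u,u'),\qquad j=l_1+l_2-l_3-l_4,\label{op2}\\
I=\tfrac h4(l_1+l_2+l_3+l_4+2),\qquad u=\tfrac\eta2(l_1-l_2),\qquad u'=\tfrac\eta2(l_3-l_4).\nonumber
\end{gather}
Thus $j$ is the change of TAM, and $w(x;\cdot,\cdot)$ is the kernel of an operator on the relative motion of a pair located at $x$.

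At fixed $l_1,l_2,j$ the variable $u'$ runs over a lattice of spacing $\eta$. Summing over rows and over columns (Schur's test) gives
\begin{equation}
\|\Op_2(w)\|\le C\sup\,(1+|j|)^2(1+|u|)^2(1+|u'|)^2\,|w_j(I;u,u')|,
\label{schur}
\end{equation}
and a similar bound holds for $\Op(a)$. We call {\em negligible} a quantity, or an operator norm, which is $O(h^N)$ for every $N$. An entry of (\ref{op2}) with a negative index has $|j|\gtrsim n$ or $|u|+|u'|\gtrsim\sqrt n$. Such entries form a negligible operator, so in intermediate steps the indices may run over all integers. Symbols may also be formal series $w=w^0+hw^1+\cdots$. We write $W\simeq\Op_2(w)$ if truncation at any order $N$ leaves an error $O(h^{N+1})$ in norm. In applications the series are truncated at a fixed, sufficiently high order.

Fix $0<I_-<1<I_+$ and let ${\cal O}$ be the set of orbitals with $I_-\le h(l+\frac12)\le I_+$. Let $\rho(I)$ be a symbol equal to $1$ on $[I_-/4,4I_+]$. Put $V^\rho=V\rho(h(T+1)/2)$, where $T=l_1+l_2$ is the TAM. Three facts are proved in the Appendix.
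\begin{description}
\item[a)] $V^\rho\simeq\Op_2(v)$ for a series $v$ of pair symbols with
\begin{equation}
v^0=\rho(I)\,I^{-1/2}\sum_q\epsilon_q\,\phi_q(u/\sqrt I)\,\phi_q(u'/\sqrt I).
\label{v0}
\end{equation}
\item[b)] $V-V^\rho$ is negligible on the states in which one of the two electrons is in ${\cal O}$.
\item[c)] The partial trace ${\rm Tr}_2V^\rho$ is diagonal, and on ${\cal O}$ it equals $2\sum_q\epsilon_q$ up to a negligible term.
\end{description}

Let us now deform the droplet. Let $\Lambda_\tau$, $-1\le\tau\le\tau_0$, be a piecewise smooth family of real symbols supported in a compact part of $I_-<I<I_+$. Let $F_\tau$, with $F_{-1}$ the identity, be the area preserving flow
\[
\dot\theta=\partial_I\Lambda,\quad \dot I=-\partial_\theta\Lambda,\qquad\hbox{that is}\qquad \dot\zeta=i\,\partial\Lambda/\partial\bar\zeta .
\]
With $\chi_\tau=\Lambda_\tau\circ F_\tau$ and $\{\chi,a\}=\chi_Ia_\theta-\chi_\theta a_I$ we have $\partial_\tau(a\circ F)=\{\chi,a\circ F\}$. Let $K_\tau$ be $\Op(\chi_\tau)$ restricted to the rows and columns in ${\cal O}$, which changes it by a negligible operator. The flow is quantized by
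\begin{equation}
ih\,\partial_\tau U_\tau=U_\tau K_\tau,\qquad U_{-1}=1 .
\label{U}
\end{equation}
The unitary $U_\tau$ is the identity outside ${\cal O}$. All estimates below are uniform in $\tau$.

The action of $U$ on the interaction is found by the method of Egorov's theorem~\cite{zworski}. Matrix multiplication shows that $(K_1+K_2)\Op_2(w)$ and $\Op_2(w)(K_1+K_2)$ have, up to negligible terms, the form (\ref{op2}), with $w_j$ replaced respectively by
\begin{align*}
&\sum_{p,\pm}\chi_p\big(I\pm\eta u+\tfrac h4(j-2p)\big)\,w_{j-p}\big(I-\tfrac h4p;\,u\mp\tfrac\eta2p,\,u'\big),\\
&\sum_{p,\pm}\chi_p\big(I\pm\eta u'-\tfrac h4(j-2p)\big)\,w_{j-p}\big(I+\tfrac h4p;\,u,\,u'\pm\tfrac\eta2p\big).
\end{align*}
Both expressions are odd in $u$ and in $u'$. The sum over the two signs removes the odd powers of $\eta$ from their Taylor series. The Taylor remainders are controlled by (\ref{schur}), because $\chi_p$ decreases rapidly in $p$. The terms of order zero coincide, and those of order $h$ give
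\begin{gather}
\frac ih[K_1+K_2,\Op_2(w)]\simeq\Op_2\big(\{\chi,w\}+i[Q,w]+O(h)\big),\label{comm}\\
Q=\chi_{II}\,u^2+\chi_{I\theta}\,(u\vartheta+\vartheta u)+\chi_{\theta\theta}\,\vartheta^2,\qquad \vartheta=\tfrac i2\partial_u .\nonumber
\end{gather}
Here $[Q,w]$ is a commutator of operators on $L^2(du)$, and $O(h)$ is a series of pair symbols.

The operator $W=(U\otimes U)^+V^\rho(U\otimes U)$ obeys $\partial_\tau W=(i/h)[K_1+K_2,W]$. We solve this equation order by order. By (\ref{comm}),
\[
\partial_\tau w^k=\{\chi,w^k\}+i[Q,w^k]+\hbox{terms containing only }w^0,\dots,w^{k-1}.
\]
Let $\omega(x,y)$, $y=(\vartheta,u)$, be the Weyl symbol of the kernel $w(x;\cdot,\cdot)$. Since $Q$ is quadratic, $i[Q,\cdot]$ acts on $\omega$ exactly as $\frac12(Q_u\partial_\vartheta-Q_\vartheta\partial_u)$, which is the linearized vector field of $\chi$. The homogeneous equation is therefore solved by the substitution
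\begin{equation}
\omega(x,y)\ \longrightarrow\ \omega\big(F(x),DF(x)\,y\big).
\label{lift}
\end{equation}
This preserves smoothness, compact support and decay. It also preserves the two parities, since $Q$ commutes with $u\to-u$. Hence every $w^k$ is a pair symbol. A truncation at order $N$ solves the operator equation up to $O(h^{N+1})$, and by unitarity it differs from $W$ by the same order. By b), $V-V^\rho$ has a negligible commutator with $K_1+K_2$. We obtain
\begin{equation}
(U\otimes U)^+V(U\otimes U)\simeq V-V^\rho+\Op_2(w).
\label{egorov}
\end{equation}

The leading term is explicit. Equation (\ref{v0}) is the kernel of $\rho\,\epsilon_{\hat q}$, with $\epsilon_q=0$ for even $q$ and $\hat q+\frac12=2|\vartheta\,\partial_\theta\zeta+u\,\partial_I\zeta|^2$ in Weyl order. Under (\ref{lift}) the function $\zeta$ is replaced by $F$, now regarded as a point of the plane. Put
\[
A=|\partial_\theta F|^2,\qquad B=\partial_\theta F\cdot\partial_IF .
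\]
The area element is $\frac12d\theta\,dI$, so $A|\partial_IF|^2-B^2=\frac14$ and $\hat q+\frac12=2A(\vartheta+Bu/A)^2+u^2/2A$. For $I$ near $1$ this gives
\begin{equation}
w^0=A^{-1/2}\,e^{iB(u^2-u'^2)/A}\sum_q\epsilon_q\,\phi_q(u/\sqrt A)\,\phi_q(u'/\sqrt A).
\label{w0}
\end{equation}

One body operators are simpler. The products of $\Op(\chi)$ and $\Op(a)$ in the two orders have the coefficients $\sum_p\chi_p(I\pm\frac h2(j-p))\,a_{j-p}(I\mp\frac h2p)$. Hence $(i/h)[K,\Op(a)]\simeq\Op(\{\chi,a\}+O(h))$, and the same iteration applies. Let $P$ be a polynomial in $\zeta,\bar\zeta$ and $\hat P$ its projection on the LLL, which is a polynomial in $\eta b^+$ and $\eta b$. It is a band matrix, and for $I$ away from zero it has the form (\ref{op1}) with a series $P+O(h)$. The part of $\hat P$ removed by the cutoff $\rho$ has no entries in the rows and columns of ${\cal O}$, and commutes with $U$. Thus
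\begin{equation}
U_\tau^+\hat PU_\tau\simeq\hat P+\Op(a_\tau),\qquad a_\tau=P\circ F_\tau-P+O(h).
\label{egorov1}
\end{equation}

Let us turn to the matrix elements near the boundary, writing now $W=\Op_2(w)$. We assume that the boundary is parametrized at constant speed:
\begin{equation}
A(\theta,1)=\lambda^2\quad\hbox{is independent of }\theta .
\label{speed}
\end{equation}
The external indices will lie within a distance $M_*\le3n^{1/4}$ of $n$. For these matrix elements $O(\eta^r)$ denotes a quantity bounded by $C_N\eta^r(1+M_*)^{p}(1+|j|)^{-N}$ for every $N$, with $p$ fixed.

By parity, $w_j$ is $uu'$ times a smooth function which is even in $u$ and in $u'$. By (\ref{mu}), (\ref{w0}) and (\ref{speed}), the value of this function at $I=1$, $u=u'=h=0$ is $\mu\lambda^{-3}\delta_{j0}$. Therefore
\begin{equation}
W_{l_1l_2;l_3l_4}=\frac{\mu\,\eta^3}{4\lambda^3}\,(l_1-l_2)(l_3-l_4)\,\delta_{j0}+O(\eta^5).
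\label{two}
\end{equation}
The shape of the droplet has dropped out of the leading term, except through its perimeter $2\pi\lambda$.

Normal ordering with respect to $|0\rangle$ also produces the one body matrix $e_{ll'}=2\sum_{k<n}W_{lk;l'k}$. Put $j=l-l'$, $m=\frac12(l+l'+1)-n$ and $\sigma_0=\eta m/2$. By (\ref{op2}),
\begin{gather*}
e_{ll'}=2\eta\sum_{r\ge0}g\big(\sigma_0+\tfrac\eta2(r+\tfrac12)\big),\\
g(\sigma)=w_j\big(I_m-\eta\sigma;\ \sigma+\tfrac\eta4j,\ \sigma-\tfrac\eta4j\big),\qquad I_m=1+hm .
\end{gather*}
The Euler--Maclaurin formula gives
\begin{equation}
e_{ll'}=4\int_0^\infty g\,d\sigma-4\int_0^{\sigma_0}g\,d\sigma+\frac{\eta^2}{24}\,g'(\sigma_0)-\frac{7\eta^4}{23040}\,g'''(\sigma_0)+O(\eta^5).
\label{em}
\end{equation}
For $|\sigma|\le|\sigma_0|$ the factorization used in (\ref{two}) shows that
\[
g=\mu\lambda^{-3}\delta_{j0}\,\sigma^2+O(\eta^4),\qquad g'=2\mu\lambda^{-3}\delta_{j0}\,\sigma+O(\eta^3),\qquad g'''=O(\eta).
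\]
The terms of (\ref{em}) containing $\sigma_0$ therefore add up to $\mu\lambda^{-3}\eta^3\delta_{j0}(m/24-m^3/6)+O(\eta^5)$.

In the first integral we split $g$ into its even and odd parts in $\sigma$. The even part contributes $2\int_{-\infty}^\infty g\,d\sigma$. By Poisson summation this is, up to a negligible term, $\sum_kW_{lk;l'k}$ with $k$ running over all integers. Only $O(n)$ values of $k$ contribute, so this sum differs negligibly from $(U^+\,{\rm Tr}_2V^\rho\,U)_{ll'}$. By c) it equals $2\sum_q\epsilon_q\,\delta_{j0}$, again up to a negligible term.

At fixed $I_m$ the function $g$ is invariant under $(\sigma,\eta)\to(-\sigma,-\eta)$. Its odd part in $\sigma$ is thus its odd part in $\eta$, say $\eta g_1+\eta^3g_3+\cdots$, with
\[
g_1=\Big[-\sigma\,\partial_Iw^0_j+\tfrac j4(\partial_u-\partial_{u'})w^0_j\Big]_{u=u'=\sigma}.
\]
From (\ref{w0}) and (\ref{mu}) we have $\int_0^\infty\sigma\,w^0(x;\sigma,\sigma)\,d\sigma=\mu\sqrt A/2$. On the diagonal we also have $(\partial_u-\partial_{u'})w^0=4i\sigma(B/A)w^0$. So $4\int_0^\infty g_1d\sigma$ is the $j$th Fourier coefficient of $-2\mu[\partial_I\sqrt A-\partial_\theta(B/\sqrt A)]$. Let ${\bf T}$, ${\bf N}$ and $\kappa(\theta,I)$ be the unit tangent, the outer normal and the curvature of the curve $F(\cdot,I)$. Then
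\[
\partial_I\sqrt A-\partial_\theta\frac{B}{\sqrt A}
={\bf T}\cdot\partial_\theta\partial_IF-\partial_\theta({\bf T}\cdot\partial_IF)
=\kappa\sqrt A\;{\bf N}\cdot\partial_IF=\frac\kappa2 ,
\]
where the last step is the conservation of area. Collecting the terms,
\begin{equation}
e_{ll'}=2\sum_q\epsilon_q\,\delta_{j0}-\mu\eta\,\kappa_j(I_m)+\eta^3\tilde f_j
-\frac{\mu\,\eta^3}{2\lambda^3}\Big(\frac{m^3}3-\frac m{12}\Big)\delta_{j0}+O(\eta^5).
\label{one}
\end{equation}
The numbers $\tilde f_j=4\int_0^\infty g_3\,d\sigma$, evaluated at $I_m=1$, do not depend on $n$ or $m$. They are the Fourier coefficients of a smooth function, which is real because $e$ is hermitian up to a negligible term.

\section{Nonlinear edge waves in the quantum Hall effect}

For small ripples on a disk, Giovanazzi, Pitaevskii and Stringari~\cite{gps} obtained a dispersion proportional to $k(k^2-1)n^{-3/2}$ from a single mode ansatz with the hard core potential, and they interpreted it as a surface tension effect. Cappelli, Trugenberger and Zemba~\cite{ctz} derived capillary frequencies from an expansion in $W_{1+\infty}$ generators. Nonlinear corrections near the disk have been studied in an effective theory based on a locality conjecture~\cite{fbs} and numerically~\cite{nc}.

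For large deformations the closest work is that of Wexler and Dorsey~\cite{wd}. They started from a classical charged fluid and, by the local induction approximation, arrived at the modified Korteweg--de Vries (mKdV) motion of curves of Goldstein and Petrich~\cite{gp}. The equation of motion is therefore not new; what is added here is its derivation from the quantum problem. Geometric energies for quantum Hall interfaces have recently been organized as an effective theory~\cite{ma}, and quantized area preserving maps have been used for noninteracting droplets~\cite{oblak}. The rigorous derivations of drift~\cite{pr} and Hartree--Fock~\cite{bbmn} dynamics in a magnetic field concern mean field regimes. The idea of approximating a wave function by a classical motion with quadratic fluctuations goes back to Hepp~\cite{hepp}; a fermionic version in a mean field regime is given in Ref.~\cite{bnpss}.

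We allow for a weak external potential, of the size at which it competes with the interaction:
\begin{equation}
H=\sum_{i<k}V_{ik}+\eta\sum_i\hat Y_i .
\label{H}
\end{equation}
Here $Y(\zeta,\bar\zeta)$ is a real polynomial bounded below, possibly zero, and $H$ is defined by the Friedrichs extension.

Let $\gamma_\tau(\theta)$, $0\le\tau\le\tau_0$, be a smooth family of simple closed counterclockwise curves in the $\zeta$ plane, bounding domains $\Omega_\tau$ of area $\pi$. We parametrize them so that $|\partial_\theta\gamma|=\lambda(\tau)$, and we assume that they move according to
\begin{equation}
\partial_\tau\gamma=v_\perp{\bf N}+v_\parallel{\bf T},\qquad v_\perp=\tfrac12\,\partial_s(\mu\kappa-Y).
\label{flow}
\end{equation}
For $Y=0$ the length is conserved, and one may take $v_\parallel=-\mu(\kappa^2-1)/4$. The general formula $\partial_\tau\kappa=-(\partial_s^2+\kappa^2)v_\perp+v_\parallel\partial_s\kappa$ then becomes the mKdV equation
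\begin{equation}
\partial_\tau\kappa=-\frac\mu2\Big[\partial_s^3\kappa+\frac{3\kappa^2-1}{2}\,\partial_s\kappa\Big].
\label{mkdv}
\end{equation}
Smooth periodic data give smooth solutions of (\ref{mkdv})~\cite{bourgain}. For $Y=0$ every smooth simple curve of area $\pi$ is thus admissible, for as long as it stays simple.

To describe the excitations we add filled orbitals $l<0$ and use the neutral sector of the resulting Fock space. The {\em level} $M$ of a state is its angular momentum relative to $|0\rangle$. The $n$ electron space is a subspace of this sector, and it contains all levels $M\le n$. We call ${\cal P}$ the projector on these levels. With colons denoting normal order relative to $|0\rangle$, put
\[
J_k=\sum_l:\!c^+_{l+k}c_l\!:\,,\qquad L_j=\sum_l\big(l+\tfrac{j+1}2-n\big):\!c^+_{l+j}c_l\!:\,.
\]
The following facts are standard~\cite{kac}. The $J_k$ are boson operators which generate the neutral sector from $|0\rangle$, with $[J_{-k},J_{k'}]=k\delta_{kk'}$ and $J_0=0$. One has $L_0=M=\sum_{k>0}J_kJ_{-k}$ and $L_j=\frac12\sum_kJ_kJ_{j-k}$ for $j\ne0$. Finally $[L_{-j},L_j]=2jM+(j^3-j)/12$. The operator
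\begin{gather}
{\sf H}(\tau)=-\frac{\mu}{2\lambda^3}\sum_{k>0}k^2J_kJ_{-k}+\sum_jd_jL_j+\sum_jf_jJ_j,\label{Heff}\\
d(\theta,\tau)=\frac{\mu\kappa^2+\partial_{\bf N}Y-2v_\parallel}{2\lambda},\nonumber
\end{gather}
is therefore a free boson Hamiltonian which does not depend on $n$. The smooth real function $f(\theta,\tau)$ is identified in the proof.

We can now state the result. We shall construct unitaries ${\cal U}_\tau$, acting on each electron separately, which quantize area preserving maps of the unit disk onto $\Omega_\tau$. Let $\psi_0$ be any fixed normalized state containing finitely many levels, and let
\[
\Psi(t)=e^{-iHt}\,{\cal U}_0\psi_0,\qquad \tau=n^{-3/2}t\in[0,\tau_0].
\]
For $\psi_0=|0\rangle$ the initial state is a Slater determinant filling $\Omega_0$. The following statements hold for all large $n$, with constants independent of $n$ and $t$.
\begin{description}
\item[i)] {\em The equation $i\partial_\tau\psi={\sf H}(\tau)\psi$, $\psi(0)=\psi_0$, has a solution with all moments of $M$ bounded on $[0,\tau_0]$. For a real phase $\varphi(t)$,}
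\begin{equation}
\big\|\Psi(t)-e^{-i\varphi(t)}\,{\cal U}_\tau{\cal P}\psi(\tau)\big\|\le\frac Cn .
\label{main}
\end{equation}
\item[ii)] {\em Let the positions $z_i$ be distributed according to $|\Psi(t)|^2$. For every polynomial $P(\zeta,\bar\zeta)$ and every $r>0$,}
\begin{equation}
{\rm Prob}\Big(\Big|\sum_iP(z_i/R)-\frac n\pi\int_{\Omega_\tau}P\,d^2\zeta\Big|>r\Big)\le C_P\Big(\frac1{r^2}+\frac1{n^2}\Big).
\label{count}
\end{equation}
\end{description}
Thus the moments of the density, which are of order $n$, are given by the curve (\ref{flow}) up to terms of order one.

We begin the proof with the construction of ${\cal U}_\tau$. Join the unit circle $\gamma_{-1}(\theta)=e^{i\theta}$ to $\gamma_0$ through smooth simple curves of area $\pi$. This can be done by rescaling the images of concentric circles under the Riemann map of $\Omega_0$, and adjusting position and parametrization. Choose a piecewise smooth path of interior points $\zeta_\tau\in\Omega_\tau$ with $\zeta_{-1}=0$.

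The velocity of the curve $\gamma_\tau-\zeta_\tau$ has zero total flux, because the area is constant. It is therefore generated by a function $\Lambda_\tau$ supported in a thin neighborhood of the curve. Indeed the normal velocity prescribes $\Lambda_\tau$ along the curve up to a constant, and the tangential velocity prescribes its normal derivative. These neighborhoods avoid the origin, so Section II applies with suitable $I_\pm$. The map $\Phi_\tau=\zeta_\tau+F_\tau$ sends $e^{i\theta}$ to $\gamma_\tau(\theta)$, and (\ref{speed}) holds for $\tau\ge0$. We define ${\cal U}_\tau$ as the $n$-fold tensor power of ${\sf T}_\tau U_\tau$, where ${\sf T}_\tau$ is the magnetic translation by $R\zeta_\tau$.

The translations commute with $V$. Up to a real constant, $ih\,{\sf T}^+\partial_\tau{\sf T}=\hat\ell$, where $\ell(\zeta)=2\,{\rm Im}(\bar\zeta\,\partial_\tau\zeta_\tau)$. Since $\partial_t=\eta^3\partial_\tau$, the generator in the moving frame is, up to a real constant,
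\begin{equation}
G={\cal U}^+H{\cal U}-i\,{\cal U}^+\partial_t{\cal U}
=\sum_{i<k}\big[(U\otimes U)^+V(U\otimes U)\big]_{ik}+\eta\sum_i\big[U^+\hat ZU-K\big]_i ,
\label{G}
\end{equation}
with $Z(\zeta)=Y(\zeta+\zeta_\tau)-\ell(\zeta)$. Let $\alpha=\langle0|G|0\rangle$. The central step is the operator relation
\begin{equation}
\big\|(G-\alpha-\eta^3{\sf H})\psi\big\|\le C\eta^5\,\|(1+M)^p\psi\|\qquad\hbox{for }\psi={\cal P}\psi,
\label{key}
\end{equation}
for some fixed $p$. It is enough to prove it for $\psi$ of definite level $M$, since summing over levels costs one more power of $1+M$.

We first need a bound on the operators in (\ref{Heff}). For $j>0$ let $t_M$ be the norm of $L_j$ on level $M$, with $t_M=0$ for $M<0$. The commutation relation gives $t_M^2\le t_{M-j}^2+2jM+j^3/12$. For $J_j$ one has in the same way $t_M^2\le t_{M-j}^2+j$. Iterating, we recover the known linear energy bound~\cite{gw}: on level $M$,
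\begin{equation}
\|L_j\|+\|J_j\|\le Cj^{3/2}(1+M).
\label{lin}
\end{equation}
Negative $j$ are covered by taking adjoints. In particular ${\sf H}$ is bounded by $C(1+M)^3$ on level $M$.

If $n^{1/4}\le M\le n$, equation (\ref{key}) is immediate. Indeed $G-\alpha$ is bounded by $Cn^2$ on these levels, and $n^2\le\eta^5M^{18}$.

Let now $M<n^{1/4}$, and insert (\ref{egorov}) and (\ref{egorov1}) in (\ref{G}). Negligible operators remain negligible when summed over the electrons or the pairs. The term $V-V^\rho$ acts on these levels as a constant, because its part of small TAM involves only filled orbitals and its part of large TAM annihilates the state.

We put the remaining terms in normal order. A normal ordered monomial which changes the level by $j$ has norm at most one. It annihilates $\psi$ unless all its indices lie within $M_*=M+|j|+1$ of $n$, so at most $CM_*^3$ monomials count for each $j$. Their coefficients decrease faster than any power of $j$. Hence the terms with $|j|\ge n^{1/4}$ are negligible, both in $G$ and in ${\sf H}$. For the other terms (\ref{two}) and (\ref{one}) apply, and remainders $O(\eta^5)$ in the coefficients add up to the right hand side of (\ref{key}). It remains to compare the leading coefficients.

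Let $S(\zeta)=(\Lambda+\ell)(\zeta-\zeta_\tau)$ be the stream function of the flow $\Phi$. On the boundary $\partial_sS=-2v_\perp$ and $\partial_{\bf N}S=2v_\parallel$. By (\ref{one}) and (\ref{egorov1}), the coefficient of $:\!c_l^+c_{l'}\!:$ in $G$ is
\begin{equation}
2\sum_q\epsilon_q\,\delta_{j0}+\eta\,D_j(1+hm)+\eta^3f_j-\frac{\mu\,\eta^3}{2\lambda^3}\Big(\frac{m^3}3-\frac m{12}\Big)\delta_{j0}+O(\eta^5),
\label{coef}
\end{equation}
where
\[
D=-\mu\kappa+(Y-S)\circ\Phi .
\]
The function $f$ is the sum of $\tilde f$ and of the coefficient of $h$ in the symbol of $U^+\hat ZU$ at $I=1$.

The term $\eta D_j(1)$ is larger than $\eta^3$ by a factor $n$, and it is here that the law of motion enters. On the boundary
\[
\partial_sD=-\partial_s(\mu\kappa-Y)+2v_\perp ,
\]
which vanishes precisely when (\ref{flow}) holds. Then $D(\theta,1)$ is a constant. Like the first term of (\ref{coef}), it multiplies $J_0=0$.

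For the next order write $\partial_I\Phi={\bf N}/2\lambda+\beta\,{\bf T}$ on the boundary, the normal component being fixed by the conservation of area. This component is independent of $\theta$, so $\partial_I\kappa=-\kappa^2/2\lambda+\beta\,\partial_s\kappa$. The terms in $\beta$ add up to $\beta\,\partial_sD=0$, and we find $\partial_ID(\theta,1)=d$. The second and third terms of (\ref{coef}) therefore give $\eta^3\sum_j(d_jL_j+f_jJ_j)$.

The cubic polynomial in (\ref{coef}) combines with the two body term. Wick's theorem gives, with $m=l+\frac12-n$,
\begin{align}
\sum_{k>0}k^2J_kJ_{-k}=&-\frac14\sum_{l_1+l_2=l_3+l_4}(l_1-l_2)(l_3-l_4):\!c^+_{l_1}c^+_{l_2}c_{l_4}c_{l_3}\!:\nonumber\\
&+\sum_l\Big(\frac{m^3}3-\frac m{12}\Big):\!c_l^+c_l\!:\,.
\label{wick}
\end{align}
The first line comes from antisymmetrizing $\frac12(l_1-l_3)^2$ in $l_3,l_4$. The second comes from the single contractions, whose coefficient is ${\rm sgn}(m)\sum_{0<k<|m|}k^2$. The two body part of $G$ is $\frac12\sum W_{l_1l_2;l_3l_4}:\!c^+_{l_1}c^+_{l_2}c_{l_4}c_{l_3}\!:$. By (\ref{two}), this part and the cubic term of (\ref{coef}) add up to $-\mu\eta^3/2\lambda^3$ times (\ref{wick}). This is the first term of $\eta^3{\sf H}$, and (\ref{key}) is proved.

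Let us now solve the boson dynamics. Restrict ${\sf H}$ to the levels $M\le M_1$, and let $\psi_M$ be the components of the corresponding solution. The terms of (\ref{Heff}) which conserve $M$ do not change its moments. For $j>0$ and integer $p\ge1$,
\[
\big[(1+M+j)^{2p}-(1+M)^{2p}\big](1+M)\le2p\,(1+j)^p\,(1+M+j)^p(1+M)^p .
\]
Together with (\ref{lin}) this gives
\begin{align*}
\Big|\frac d{d\tau}\|(1+M)^p\psi\|^2\Big|&\le C\sum_{j>0}(|d_j|+|f_j|)\,j^{p+3/2}\sum_M(1+M+j)^p\|\psi_{M+j}\|\,(1+M)^p\|\psi_M\|\\
&\le C_p\,\|(1+M)^p\psi\|^2 .
\end{align*}
By Gronwall's inequality all moments are bounded, uniformly in $M_1$. The solution with cutoff $M_1$ then satisfies the equation with any larger cutoff up to an error $O(M_1^{-N})$, for every $N$. The solutions therefore converge as $M_1\to\infty$, and the limit $\psi(\tau)$ obeys the same bounds.

Put $\varphi(t)=\int_0^t\alpha\,dt'$ and $\Psi_a=e^{-i\varphi}\,{\cal U}_\tau{\cal P}\psi(\tau)$. This vector is a translate of a finite combination of Slater determinants, so it lies in the domain of $H$. We have
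\[
(H-i\partial_t)\Psi_a=e^{-i\varphi}\,{\cal U}_\tau\Big\{(G-\alpha-\eta^3{\sf H}){\cal P}\psi+\eta^3[{\sf H},{\cal P}]\psi\Big\}.
\]
The first term in braces is $O(\eta^5)$ by (\ref{key}). So is the second, since (\ref{lin}) gives $\|[{\sf H},{\cal P}]\psi\|\le Cn^{-1}\|(1+M)^2\psi\|$. Integrating over a time $t\le\tau_0\eta^{-3}$, and using the unitarity of $e^{-iHt}$, gives $\|\Psi-\Psi_a\|\le C\eta^2$. This proves i).

To prove ii), let $\bar P=(n/\pi)\int_{\Omega_\tau}P\,d^2\zeta$. Since $\Psi_a$ lies in the LLL,
\[
\Big\|\Big(\sum_iP(z_i/R)-\bar P\Big)\Psi_a\Big\|^2=\Big\|\Big(\sum_i\hat P_i-\bar P\Big)\Psi_a\Big\|^2+\Big\langle\Psi_a,\sum_i\big(\widehat{|P|^2}-\hat P^+\hat P\big)_i\Psi_a\Big\rangle .
\]
The operator in the last bracket is $h$ times a polynomial in $\eta b^+$ and $\eta b$ with bounded coefficients. Before the translation, $\Psi_a$ contains only orbitals $l\le Cn$. The last term is therefore $O(hn)=O(1)$.

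In the first term we pass to the moving frame and use (\ref{egorov1}). The normal ordered part is bounded by a power of $1+M$, by the counting of monomials used above. The constant part is
\[
\sum_{l<n}\big[(P\circ\Phi)_0\big(h(l+\tfrac12)\big)+O(h)\big]=n\int_0^1(P\circ\Phi)_0(I)\,dI+O(1)=\bar P+O(1).
\]
Hence the first term is also $O(1)$. If $E$ is the event in (\ref{count}), Chebyshev's inequality and (\ref{main}) give $\|1_E\Psi\|\le\|1_E\Psi_a\|+C/n\le C/r+C/n$. This proves ii).

The meaning of ${\sf H}$ is seen from the Heisenberg equation for the edge density $\varrho(\theta)=\sum_kJ_ke^{-ik\theta}$,
\[
\partial_\tau\varrho=-\partial_\theta\Big[\frac{\mu}{2\lambda^3}\,\partial_\theta^2\varrho+d\,\varrho+f\Big].
\]
Its homogeneous part is the linearization of (\ref{flow}), with $\varrho$ proportional to $\lambda$ times the normal displacement. The source $f$ accounts for a correction of relative order $1/n$ to the shape.

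The small ripples of Ref.~\cite{marsili} correspond to the static circle with $Y=0$. Here ${\cal U}=1$, $\lambda=\kappa=1$, $v_\parallel=0$ and $d=\mu/2$, while $f$ is constant by rotational symmetry. Equation (\ref{key}) then says that the eigenvalues of $H$ at level $M\le n$ are, with multiplicities,
\begin{equation}
E=E_0-\frac{\mu}{2\,n^{3/2}}\sum_kn_k\,k(k^2-1)+O\big(n^{-5/2}(1+M)^p\big),\qquad\sum_kk\,n_k=M,
\label{spec}
\end{equation}
where $E_0$ is the energy of the filled disk and the $n_k$ are boson occupation numbers. On a fixed level the power sum $S_k^+=\sum_l\sqrt{(l+k)!/l!}\,c^+_{l+k}c_l$ equals $n^{k/2}[J_k+O(1/n)]$. So, for the interactions (\ref{V}), the creation operators and the power $n^{-3/2}$ given in Ref.~\cite{marsili} are correct, while the dependence on $k$ is cubic rather than linear. Equation (\ref{spec}) is the capillary law of Refs.~\cite{gps,ctz}, with an error bound. As a check, the potential $a\nabla^2\delta$ has $\epsilon_1=a/4\pi$, and (\ref{spec}) gives $a\,k(1-k^2)/(4\pi^{3/2}n^{3/2})$ for one boson. This is Eq.~(12) of Ref.~\cite{gps}.

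In summary, the free boson picture of edge waves at $\nu=1$ holds around every smooth simple solution of the nonlinear law (\ref{flow}), and not only around the disk. That law follows from the Schr\"odinger equation, with a single coefficient $\mu$ fixed by the pair energies. In particular, for $Y=0$ the rigidly rotating simple curves of Ref.~\cite{wd} describe motions of the interacting electrons, over any fixed number of revolutions as $n\to\infty$.

A last remark concerns the limits of the proof. The constants depend on $\tau_0$, and nothing is asserted after the boundary touches itself. The unscreened Coulomb potential is excluded by (\ref{V}). The normal ordering of Section II uses the fact that $|0\rangle$ is a Slater determinant, so the extension to $\nu=1/m$ proposed in Ref.~\cite{marsili} is not established here.

\section*{Appendix: Pair wave functions at large TAM}

The convergence of the pair wave functions to Hermite functions was noted in Ref.~\cite{marsili}. We need it to all orders, with control in $q$. Let $b_\pm=(b_1\pm b_2)/\sqrt2$. The RAM is
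\[
\hat q=b_-^+b_-=\tfrac12\big(T-b_1^+b_2-b_2^+b_1\big),
\]
and at fixed $T$ its eigenvalues $0,\dots,T$ are simple. Put $\Delta=\sqrt{2/(T+1)}$ and $\xi=\Delta(l_1-l_2)/2$. On this lattice of spacing $\Delta$,
\[
\big[(\hat q+\tfrac12)\phi\big](\xi)=\frac1{\Delta^2}\Big[\phi(\xi)-\frac12\sum_\pm\sqrt{1-\Delta^2(\xi\pm\Delta/2)^2}\;\phi(\xi\pm\Delta)\Big].
\]
The Taylor series of the right hand side is $\frac12(-\phi''+\xi^2\phi)+\sum_{k\ge1}\Delta^{2k}{\cal D}_k\phi$. The ${\cal D}_k$ are symmetric differential operators with polynomial coefficients, and they commute with $\xi\to-\xi$. Each maps $\phi_q$ to a combination of the $\phi_{q'}$ with $|q'-q|$ bounded, with coefficients growing at most as a power of $q$.

Rayleigh--Schr\"odinger perturbation theory therefore gives formal normalized eigenfunctions $\phi_q+\sum_k\Delta^{2k}\phi_{q,k}$. The $\phi_{q,k}$ are combinations of the same type and have the parity of $\phi_q$. Call $\phi_q^{(N)}$ the truncation at order $N$. In the norm $(\Delta\sum_\xi|\cdot|^2)^{1/2}$, Taylor's formula shows that it solves the lattice equation up to an error
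\begin{equation}
C_N\,\Delta^{2N+2}(1+q)^{C_N}.
\label{err}
\end{equation}
By Poisson summation and the decay of the Hermite functions, its norm differs from one by an error of the same form.

If $\Delta^2(1+q)^{C_N}$ is small enough, the approximate eigenvalue is within $\frac14$ of $q+\frac12$. The exact eigenvalues have unit spacing, so $\Pi_q$ differs in norm from the matrix $\Delta\,\phi_q^{(N)}(\xi)\phi_q^{(N)}(\xi')$ by at most (\ref{err}). For the remaining $q$ the same bound holds after increasing $C_N$, since both operators are bounded by a power of $1+q$. We now multiply by $\epsilon_q$ and sum. By (\ref{V}) the errors are summable, and the coefficient of each power of $\Delta^2$ is a rapidly decreasing kernel, odd in $\xi$ and in $\xi'$. Since $I=h(T+1)/2$, we have $\Delta=\eta/\sqrt I$ and $\xi=u/\sqrt I$. This proves a).

Next, $l_1-l_2=b_+^+b_-+b_-^+b_+$ changes $q$ by one unit. At fixed $T$ this gives $\|(l_1-l_2)^k\Pi_q\|\le[4T(q+k)]^{k/2}$. Hence $V$ is $O(T^{-N})$, for every $N$, on the states with $|l_1-l_2|\ge T/2$. If $l_1\in{\cal O}$ and $\rho(h(T+1)/2)\ne1$, then necessarily $T+1>8I_+n$ and $l_2-l_1\ge T/2$. This proves b).

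Finally, $\Pi_q$ is an integral over magnetic translations of a rank one operator. Its partial trace is thus translation invariant, and so it is a multiple of the identity. On the orbital $l_1=0$ it equals $\sum_T\binom Tq2^{-T}=2$, so that ${\rm Tr}_2V=2\sum_q\epsilon_q$. On ${\cal O}$ the cutoff changes this by a sum of terms $O(T^{-N})$ over $T+1>8I_+n$, which is negligible. The partial trace is diagonal because $V^\rho$ conserves $T$. This proves c).

\begin{thebibliography}{99}
\bibitem{wen} X.-G. Wen, Phys. Rev. B {\bf 43}, 11025 (1991).
\bibitem{sws} M. Stone, H. W. Wyld and R. L. Schult, Phys. Rev. B {\bf 45}, 14156 (1992).
\bibitem{marsili} M. Marsili, {\em Pair description of the FQHE with application to edge waves}, arXiv preprint (September 1993).
\bibitem{haldane} F. D. M. Haldane, Phys. Rev. Lett. {\bf 51}, 605 (1983).
\bibitem{zworski} M. Zworski, {\em Semiclassical Analysis} (American Mathematical Society, Providence, 2012), Chap. 11.
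\bibitem{gps} S. Giovanazzi, L. Pitaevskii and S. Stringari, Phys. Rev. Lett. {\bf 72}, 3230 (1994); the equation number refers to cond-mat/9311057.
\bibitem{ctz} A. Cappelli, C. A. Trugenberger and G. R. Zemba, Ann. Phys. (N.Y.) {\bf 246}, 86 (1996), cond-mat/9407095.
\bibitem{fbs} R. Fern, R. Bondesan and S. H. Simon, {\em Effective edge state dynamics in the fractional quantum Hall effect}, arXiv:1805.04108.
\bibitem{nc} A. Nardin and I. Carusotto, {\em Linear and nonlinear edge dynamics of trapped fractional quantum Hall droplets}, arXiv:2203.02539.
\bibitem{wd} C. Wexler and A. T. Dorsey, Phys. Rev. Lett. {\bf 82}, 620 (1999), cond-mat/9810015; Phys. Rev. B {\bf 60}, 10971 (1999), cond-mat/9905042.
\bibitem{gp} R. E. Goldstein and D. M. Petrich, Phys. Rev. Lett. {\bf 67}, 3203 (1991).
\bibitem{ma} K. K. W. Ma, {\em An effective string theory toolbox for quantum Hall interfaces I}, arXiv:2608.06097.
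\bibitem{oblak} B. Oblak, B. Lapierre, P. Moosavi, J.-M. St\'ephan and B. Estienne, {\em Anisotropic quantum Hall droplets}, arXiv:2301.01726.
\bibitem{pr} D. P\'erice and N. Rougerie, {\em Gyrokinetic limit of the 2D Hartree equation in a large magnetic field}, arXiv:2403.19226.
\bibitem{bbmn} N. Benedikter, C. Boccato, D. Monaco and N. N. Nguyen, {\em Derivation of Hartree--Fock dynamics and semiclassical commutator estimates for fermions in a magnetic field}, arXiv:2503.16001.
\bibitem{hepp} K. Hepp, Commun. Math. Phys. {\bf 35}, 265 (1974).
\bibitem{bnpss} N. Benedikter, P. T. Nam, M. Porta, B. Schlein and R. Seiringer, Ann. Henri Poincar\'e {\bf 23}, 1725 (2022).
\bibitem{bourgain} J. Bourgain, Geom. Funct. Anal. {\bf 3}, 209 (1993).
\bibitem{kac} V. G. Kac and A. K. Raina, {\em Bombay Lectures on Highest Weight Representations of Infinite Dimensional Lie Algebras} (World Scientific, Singapore, 1987).
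\bibitem{gw} R. Goodman and N. R. Wallach, J. Funct. Anal. {\bf 63}, 299 (1985).
\end{thebibliography}
\end{document}
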